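# Kapustin–Witten instantons for every simple gauge group, and a Kobayashi–Hitchin correspondence on the half-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the ℝ-invariant solutions of the Kapustin–Witten equations on $(0,\infty)\times\mathbb R^2\times\mathbb R$ with generalized Nahm pole boundary conditions, under a growth condition at infinity. We allow any compact simple gauge group, any finite set of knots, any Higgs field with polynomial invariants, and any real symmetry breaking. In particular we construct the analogues of Taubes's instantons for every group and determine their full moduli spaces. We also prove the count of solutions with complex symmetry breaking predicted by Gaiotto and Witten.

## 1. Introduction

Let $X=(0,\infty)\times\mathbb C$, with points $x=(t,z)$ and $r=|x|$. Let $K$ be a compact simple Lie group. Consider pairs $\Psi=(A,\mathfrak a)$, where $A$ is a connection on $X$ and $\mathfrak a_1,\mathfrak a_2,\mathfrak a_3$ are $\mathfrak k$-valued functions. Put
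$$D_1=\nabla_1+i\nabla_2,\qquad D_2=\Phi=\mathfrak a_1-i\mathfrak a_2,\qquad D_3=\nabla_t-i\mathfrak a_3 .$$
The ℝ-invariant Kapustin–Witten equations, or extended Bogomolny equations, are
$$[D_l,D_m]=0,\qquad \sum_l[D_l,D_l^\dagger]=0. \tag{1}$$

### Known results

Gaiotto and Witten [GW, §2] predicted a holomorphic description of the solutions. The following has been proved on $X$ for $K=SU(2)$ and nilpotent $\Phi$.

* He and Mazzeo [HM1] constructed the diagonal solutions.
* Taubes [T2] constructed *instantons*, which interpolate between Witten's model solutions [W] of charge $m+2p$ at $t=0$ and charge $m$ at $t=\infty$. They form a family $\mathbb C^{p-1}\times\mathbb C^*$. Their asymptotics are analysed in [T1].
* Dimakis [Di] allowed several knots and classified the solutions asymptotic to a model at infinity.
* Sun [Su] constructed solutions with real symmetry breaking, where $\mathfrak a_3$ has a nonzero limit.

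Complex symmetry breaking, where $\Phi$ is not nilpotent, is left open in [Su]. A sequel on constant diagonal $SU(2)$ Higgs fields is announced in [Di]. In higher rank, Mikhaylov [Mi] found formulas for the model solutions. He and Mazzeo [HM2] proved a correspondence for $SU(n)$ with $\mathbb C$ replaced by a compact surface.

This paper removes both the restriction on the group and the nilpotency assumption.

### Notation

Since $X$ is contractible, we may take $K$ of adjoint type. Let $G\subset GL(\mathfrak g)$ be its complexification, with opposite Borel subgroups $B=TN$ and $TN_-$ and Weyl group $W$. Let $\mathfrak h_{\mathbb R}$ be the real span of the coroots. Let $\alpha_i$ be the simple roots, $\omega_i$ the fundamental weights, and $v_i$ unit highest weight vectors of weight $\omega_i$.

Normalize the simple root vectors $e_i$ and $f_i=e_i^\dagger$ so that the elements $h_i=[e_i,f_i]$ have sum $h$ with $\alpha_i(h)=2$ for all $i$. Put $f=\sum f_i$. We write $G[z]$, $N[z]$, $\mathfrak b[z]$ for polynomial maps.

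For each dominant coweight $\lambda$ there is a scale-invariant model solution $\Psi_\lambda$, constructed in §3. Its Higgs field in a holomorphic frame is $\varphi_\lambda=\sum z^{\alpha_i(\lambda)}f_i$. The model $\Psi_0$ is the Nahm pole.

Fix finitely many *knots* $z_j\in\mathbb C$ with nonzero dominant coweights $\lambda_j$. All other points have weight $0$. Put
$$P_i=\prod_j(z-z_j)^{\alpha_i(\lambda_j)},\qquad \varphi_*=\sum_iP_if_i .$$
Fix also a dominant $\xi\in\mathfrak h_{\mathbb R}$. We consider three conditions on a solution.

**(B)** Each $z_0\in\mathbb C$, of weight $\lambda$ say, admits a gauge near $(0,z_0)$ in which $t\,|\Psi-\Psi_\lambda(t,z-z_0)|\to0$ as $x\to(0,z_0)$. No rate is assumed.

**(P)** The invariant polynomials of $\Phi$, which are entire functions of $z$ by (1), are polynomials.

**(S$_\xi$)** We have $t|\mathfrak a_3|\le C(1+r)$. Moreover, write the $D_3$-parallel transport from $(1,z)$ to $(t,z)$ as an element of $Ke^{\xi(t,z)}K$ with $\xi(t,z)$ dominant. Then $\xi(t,z)/t\to\xi$ as $t\to\infty$, for every $z$.

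Condition (S$_\xi$) expresses the real symmetry breaking $i\mathfrak a_3\to\xi$ through growth rates. If $t|\mathfrak a|$ is bounded, as Taubes assumes, then $\Phi$ is nilpotent and (P) and (S$_0$) hold.

Let $\mathfrak p_\xi$ be the sum of the eigenspaces of $\operatorname{ad}\xi$ with eigenvalue $\le0$. Let $\mathfrak n_\xi$ be its nilradical and $P_\xi$ the corresponding subgroup. An *invariant flag of type $\xi$* for $\varphi\in\mathfrak g[z]$ is an algebraic family $\mathfrak p:\mathbb C\to G/P_\xi$ of conjugates of $\mathfrak p_\xi$ with $\varphi(z)\in\mathfrak p(z)$. For $\xi=0$ this is no extra datum.

### Results

**Theorem A.** *Gauge classes of solutions of (1) satisfying (B), (P) and (S$_\xi$) are in bijection with $N[z]$-conjugacy classes of pairs $(\varphi,\mathfrak p)$, where $\varphi\in\varphi_*+\mathfrak b[z]$ and $\mathfrak p$ is an invariant flag of type $\xi$. Here $\varphi$ is $\Phi$ written in a holomorphic frame. If $\xi=0$, then $t|\mathfrak a_3|\le C\log(2+r)$.*

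**Corollary B (complex symmetry breaking).** *Prescribe polynomial invariants for $\Phi$ that are regular semisimple at each knot. Up to gauge, exactly $\prod_j|W\lambda_j|$ solutions satisfy (B) and (S$_0$) and have these invariants.*

For $SU(2)$ with $d$ knots this is the number $2^d$ predicted in [GW, §2.5].

For dominant coweights $\lambda,\mu$, let $\mathcal I(\lambda,\mu)$ be the set of $n\in N_-(\mathbb C[z^{-1}])$ such that:

* $n(\infty)=1$;
* $\operatorname{Ad}_n\varphi_\mu$ is polynomial in $z$;
* for each $i$, the vector $nv_i$ has a pole of order exactly $\omega_i(\lambda-\mu)$ at $0$.

**Theorem C (instantons).** *Put a single knot of weight $\lambda$ at $0$. Gauge classes of solutions satisfying (B) with $t|\mathfrak a|$ bounded are in bijection with $\bigsqcup_\mu\mathcal I(\lambda,\mu)$. The solution attached to a point of $\mathcal I(\lambda,\mu)$ satisfies the following, each in a suitable gauge:*
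$$t|\Psi-\Psi_\lambda|\le C\sqrt t\ \ (t\le1),\qquad t|\Psi-\Psi_\mu|\to0\ \ (r\to\infty),\qquad t|\Psi-\Psi_0|\le C(t/|z|)^{7/4}\ \ (t\le|z|).$$
*It also satisfies $\int_{|z|>R}|F_A|^2\le C/R$ for all $R>0$.*

These are the analogues of Taubes's conditions [T2, (1.9)–(1.10)]. So for $\mu\neq\lambda$, the set $\mathcal I(\lambda,\mu)$ is the whole moduli space of instantons from $\lambda$ to $\mu$. For $SU(2)$ it consists of the polynomials of degree $p$ in $z^{-1}$ without constant term, which is Taubes's $\mathbb C^{p-1}\times\mathbb C^*$.

Write $\mu\le\lambda$ if $\lambda-\mu$ is a sum of positive coroots.

**Theorem D (selection rules).** *Let $\lambda,\mu$ be dominant coweights.*

1. *Suppose $\lambda-\mu=p\beta^\vee$ with $p\ge1$, where the positive root $\beta$ is long in the root subsystem spanned by its support. (In types A, D, E every root counts as long.) Then $\mathcal I(\lambda,\mu)\supset\mathbb C^{p-1}\times\mathbb C^*$.*
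2. *A nonempty finite chain of instantons leads from $\lambda$ to $\mu$ if and only if $\mu<\lambda$. Hence $\Psi_\lambda$ is the only solution in Theorem C if and only if $\lambda$ is zero or minuscule.*
3. *For $SU(3)$, write $\lambda-\mu=k_1\alpha_1^\vee+k_2\alpha_2^\vee$ with integers $k_1\ge k_2\ge0$, relabelling if necessary, and put $m_i=\alpha_i(\mu)$. Then $\mathcal I(\lambda,\mu)\ne\emptyset$ if and only if either $k_1=k_2$, or $(j-m_1)^+=(k_1-j-m_2)^+$ for some integer $0\le j\le k_2$.*

So the obvious generalization of Taubes's parity rule holds for chains but fails for single instantons. For example, $SU(3)$ has no instanton from $3\alpha_1^\vee+2\alpha_2^\vee$ to $0$.

All bijections here are bijections of sets. For $\xi\ne0$ we do not prove the pointwise convergence of $\mathfrak a_3$ that Sun obtains in his setting.

The existence proof uses no approximate solution at infinity. It adapts the domination principle of Li and Mochizuki [LM] for Higgs bundles on non-compact surfaces, and combines it with Simpson's estimate and Kostant's slice.

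## 2. Tools

### Metrics

Given $g:X\to G$ and a holomorphic $\varphi:\mathbb C\to\mathfrak g$, define $\Psi(g,\varphi)$ by
$$D_1=g\circ2\partial_{\bar z}\circ g^{-1},\qquad D_2=\operatorname{Ad}_g\varphi,\qquad D_3=g\circ\partial_t\circ g^{-1}.$$
Every solution of the commutator equations has this form, because holomorphic $G$-bundles on $\mathbb C$ are trivial.

We call $H=g^\dagger g$ a *metric*. Gauge classes correspond to pairs $(H,\varphi)$ modulo holomorphic frame changes $(H,\varphi)\mapsto(\psi^\dagger H\psi,\operatorname{Ad}_\psi^{-1}\varphi)$. The *Iwasawa gauge* is the choice $g=e^{u/2}n$ with $u\in\mathfrak h_{\mathbb R}$ and $n\in N$.

The last equation in (1) becomes
$$M(H):=\partial_t(H^{-1}\partial_tH)+4\partial_{\bar z}(H^{-1}\partial_zH)-[\varphi,H^{-1}\varphi^\dagger H]=0. \tag{2}$$
For a nonzero holomorphic vector $v(z)$ in any representation of $\mathfrak g$, differentiating twice gives
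$$|v|^2\Delta\log|v|^2=\langle M(H)v,v\rangle+\sum_l|(D_l^\dagger v)^\perp|^2-|(\varphi v)^\perp|^2 . \tag{3}$$
Here norms and adjoints are those of $H$, and $\perp$ denotes the component orthogonal to $v$.

Let $d(H,H')$ be the logarithm of the largest eigenvalue of $H^{-1}H'$ on $\mathfrak g$. The spectrum is invariant under inversion, so $d$ is a $G$-invariant distance. The path $t\mapsto H(t,z)$ has speed $2\|\mathfrak a_3\|$, where $\|\cdot\|$ is the operator norm on $\mathfrak g$.

### Subharmonic functions

**Lemma 1.** *Let $w\ge0$ be continuous and subharmonic.*

*(a) Suppose $w$ is bounded on a half-ball of radius $\rho$ centred on $\partial X$, and tends to $0$ at all but finitely many points of the flat face. Then $w\le C(t/\rho)\sup w$ on the concentric half-ball of radius $\rho/2$.*

*(b) Suppose $w$ is defined on $X$, is locally Lipschitz, and extends continuously by $0$ to $\partial X$. If $t|\partial_tw|\le C(1+r)$, then $w\le C't$. If $t|\partial_tw|\le C\log(2+r)$, then $w=0$.*

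*Proof.* Part (a) is comparison with the harmonic measure of the curved face.

For (b), let $Q_\rho=\{t\le\rho,\ |z|\le\rho\}$. Put $w_\rho=\sup_{Q_\rho}w$ and $m=\sup_{Q_{2R}}t|\partial_tw|$. Take $R\le\rho<\rho'\le2R$. By (a), $w\le w_{\rho'}/2$ at the points of $Q_\rho$ with $t\le c(\rho'-\rho)$, for a small absolute constant $c$. Integrating upwards in $t$ gives
$$w_\rho\le\tfrac12w_{\rho'}+m\log\frac{2R}{c(\rho'-\rho)}.$$
Iterating along $\rho_k=(2-2^{-k})R$ gives $w_R\le Cm$. Now apply (a) with radius $R\to\infty$. ∎

Since $-\Delta\sqrt t=\frac14t^{-3/2}$, the inequality $\Delta w\ge-Ct^{-3/2}$ makes $(w-4C\sqrt t)^+$ subharmonic. We use this repeatedly.

### The metric equation

**Lemma 2.** *Fix $\varphi$.*

*(a) Any two metrics satisfy $\Delta d(H,H')\ge-\|M(H)\|_H-\|M(H')\|_{H'}$ as distributions.*

*(b) On a closed ball in $X$, equation (2) has a unique solution with given smooth boundary values.*

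*Proof.* Give $X\times(S^1)^3$ the flat Kähler structure with complex coordinates $z$, $t+iy_1$, $y_2+iy_3$. The commuting operators
$$2\partial_{\bar z},\qquad \partial_t+i\partial_{y_1},\qquad \partial_{y_2}+i\partial_{y_3}+\operatorname{ad}\varphi$$
make the trivial bundle $E$ with fibre $\mathfrak g$ holomorphic. For metrics independent of $y$, (2) is the Hermitian Yang–Mills equation on $E$.

(a) For local holomorphic sections $v$ of $E$ and $\eta$ of $E^*$,
$$d(H,H')\ge\log|\eta(v)|^2-\log|v|_H^2-\log|\eta|_{H'}^2 .$$
At a given point, choose their values to give equality. Choose their first derivatives so that their Chern derivatives, for $H$ and $H'$ respectively, vanish there. The Laplacian of the right side at that point is then at least $-\|M(H)\|-\|M(H')\|$. This proves the inequality in the barrier sense, hence as distributions.

(b) Donaldson [Do, Theorem 1] proved that the Hermitian Yang–Mills Dirichlet problem on a compact Kähler manifold with nonempty boundary has a unique solution. By uniqueness, this solution $H$ is independent of $y$.

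It remains to show that $H=g^\dagger g$ with $g\in G$. The function $\log\det H$ is harmonic, so $\det H=1$. The Lie bracket is a holomorphic section of $E^*\otimes E^*\otimes E$, so its norm is subharmonic.

Among Hermitian forms of determinant one, the standard form is a critical point of this norm, because it is $K$-invariant and $\mathfrak g$ is irreducible. By Kempf–Ness [KN], critical points are minima and form one orbit of the stabilizer of the bracket. So the minima are exactly the forms $g^\dagger g$. The boundary values are minima, and the maximum principle shows that all values are. ∎

**Lemma 3.** *Let $H$ solve (2) on the ball $B_\rho(x_0)$, where $x_0=(t_0,z_0)$.*

*(a) $|\mathfrak a_3|(x_0)\le C\rho^{-1}\sup d\big(H(t,z),H(2t_0-t,z)\big)$.*

*(b) $|\Phi|(x_0)\le C(\rho^{-1}+\ell)$, where $\ell$ bounds the eigenvalues of $\operatorname{ad}\varphi$ on the ball.*

*(c) Let $\rho=1$ and $|\varphi|+d(H,1)\le C_0$. Then every $C^k$ norm of $H$ on $B_{1/2}$ is bounded in terms of $k$ and $C_0$. Two such pairs satisfy*
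$$\|H-H'\|_{C^k(B_{1/2})}\le C\sup\big(d(H,H')+|\varphi-\varphi'|\big).$$

*Proof.* (a) The reflected metric $H(2t_0-t,z)$ also solves (2). Its distance from $H$ is therefore subharmonic, and it vanishes on $t=t_0$. Apply Lemma 1(a) on the half-ball $t>t_0$ and differentiate at $x_0$.

(b) This is Simpson's argument [Si]. Taking $v=\varphi$ in (3) gives $\Delta\log|\Phi|^2\ge|[\Phi,\Phi^\dagger]|^2/|\Phi|^2$. A nonzero nilpotent element is not normal. By homogeneity and compactness, the right side is at least $c|\Phi|^2$ wherever $|\Phi|>C\ell$.

Put $y=\rho^2-|x-x_0|^2$. At a maximum of $y|\Phi|$, either $|\Phi|\le C\ell$ or $c|\Phi|^2\le-2\Delta\log y\le C\rho^2y^{-2}$. Both cases give the claim.

(c) Equation (2) expresses $\Delta H$ as a quadratic form in $\nabla H$ plus a term of order zero. By elliptic regularity it suffices to bound $\nabla H$ on smaller balls.

Suppose there is no such bound. Rescale at points maximizing $|\nabla H|$ times the distance to the boundary of a slightly smaller ball. A subsequence converges in $C^1_{\rm loc}$ to a bounded solution on $\mathbb R^3$ with $\varphi=0$ and $|\nabla H(0)|=1$. By (a) it is independent of $t$. Then $d(H,H(0))$ is a bounded subharmonic function on $\mathbb C$, so it vanishes. This is a contradiction.

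Finally, $H-H'$ solves a linear elliptic system with controlled coefficients and with source controlled by $\varphi-\varphi'$. This gives the last estimate. ∎

Let $\Omega_k$ be the ball of radius $k$ centred at $(k+1/k,0)$. Each compact subset of $X$ lies in $\Omega_k$ for all large $k$.

**Lemma 4.** *Let $H'$ be a metric on $X$, and let $b\ge0$ be smooth with $-\Delta b\ge\|M(H')\|$. Then (2) has a solution $H$ with $d(H,H')\le b$.*

*Proof.* Solve (2) on $\Omega_k$ with boundary values $H'$. By Lemma 2(a) and the maximum principle, the solutions satisfy $d(H_k,H')\le b$. By Lemma 3(c), a subsequence converges. ∎

### Kostant's slice

Put
$$S=f+\ker\operatorname{ad}\Big(\sum e_i\Big),\qquad Z=\Big\{\sum p_if_i:\ \text{all }p_i\ne0\Big\}+\mathfrak b .$$
Kostant [Ko] proved that $S$ consists of regular elements, that the invariant polynomials identify $S$ with $\mathfrak g/\!/G$, and that $N\times S\to f+\mathfrak b$ is an isomorphism of varieties. Hence so is $B\times S\to Z$.

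Let $\gamma:Z\to B$ be the regular map defined by $\zeta\in\operatorname{Ad}_{\gamma(\zeta)}S$. Since $t\operatorname{Ad}_{t^{h/2}}$ preserves $S$,
$$g\,\gamma(\zeta)=\gamma(\operatorname{Ad}_g\zeta)=\gamma(t\operatorname{Ad}_g\zeta)\,t^{h/2}\qquad(g\in B,\ t>0). \tag{4}$$

## 3. Diagonal solutions and models

For $\varphi=\varphi_*$ and $u:X\to\mathfrak h_{\mathbb R}$,
$$M(e^u)=\Delta u+\sum_i|P_i|^2e^{-\alpha_i(u)}h_i .$$
Put $r_j=|x-(0,z_j)|$ and $u'=(\log t)h+2\sum_j(\log r_j)\lambda_j$. Then
$$M(e^{u'})=2\sum_j\frac{\lambda_j}{r_j^2}+\frac1{t^2}\sum_i\Big(\prod_j\big(1-t^2/r_j^2\big)^{\alpha_i(\lambda_j)}-1\Big)h_i=O\Big(\sum_jr_j^{-2}\Big).$$
Since $-\Delta\log(1+t/r_j)=r_j^{-2}$, Lemma 4 applies.

The solution it gives is $T$-valued. Indeed, the frame change $e^{i\theta h}$ fixes the boundary values on $\Omega_k$ and multiplies $\varphi_*$ by a phase, which does not change (2). By uniqueness each $H_k$ commutes with all $e^{i\theta h}$.

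We obtain a solution $H_*=e^{u_*}$ with
$$u_*=(\log t)h+2\sum_j(\log r_j)\lambda_j+O\Big(\sum_jt/r_j\Big). \tag{5}$$
It is the only such solution, by Lemma 2(a) and Lemma 1(a) with $\rho\to\infty$.

For a single knot of weight $\lambda$ at $0$, write $H_\lambda=e^{u_\lambda}$ for $H_*$, and define $\Psi_\lambda=\Psi(e^{u_\lambda/2},\varphi_\lambda)$. By uniqueness, the error term in (5) is then dilation invariant, and for $SU(2)$ we recover Witten's models. On the axis $z=0$ we get $i\mathfrak a_3=(h/2+\lambda)/t$, so different weights give different asymptotics.

On $B_{t_0/2}(x_0)$, change frame by the constant $e^{-u_*(x_0)/2}$ and rescale to unit size. By (5), $(H_*,\varphi_*)$ is then uniformly bounded, so Lemma 3(c) applies. In particular $t^k|\nabla^ku_*|\le C_k$ for $k\ge1$. Moreover, if $(H,\varphi)$ is another solution, then in the Iwasawa gauge
$$t_0\,|\Psi(g,\varphi)-\Psi(e^{u_*/2},\varphi_*)|(x_0)\le C\sup_{B_{t_0/2}(x_0)}\big(d(H,H_*)+t|\varphi-\varphi_*|_{H_*}\big), \tag{6}$$
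as long as the supremum stays bounded.

From now on let $\varphi\in\varphi_*+\mathfrak b[z]$. By (5), $|\varphi_*|_{H_*}\le C/t$, while $|\varphi-\varphi_*|_{H_*}$ is bounded by a power of $2+r$. So, with $M$ taken with respect to $\varphi$, there is $q$ such that
$$\|M(H_*)\|\le(2+r)^q/t. \tag{7}$$

Call a solution $H$ of (2) **adapted** if $d(H,H_*)=O(\sqrt t)$ on bounded subsets of $X$.

*Adapted solutions satisfy (B).* To see this, let $z_0$ have weight $\lambda$, and change frame near $z_0$ by $\prod_{z_j\ne z_0}(z-z_j)^{-\lambda_j}$. This turns $\varphi_*$ into $\varphi_\lambda(z-z_0)$. By (5) and Lemma 1(a), it turns $H_*$ into a metric within $O(t)$ of the translated $H_\lambda$. Now (6), applied to that model, gives (B) with error $O(\sqrt t)$.

## 4. Existence without real symmetry breaking

**Proposition 5.** *Every $\varphi\in\varphi_*+\mathfrak b[z]$ has an adapted solution $H_\varphi$ with*
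$$d(H_\varphi,H_*)+t|\mathfrak a_3|\le C\log(2+r). \tag{8}$$

*Proof.* Let $H_k$ solve (2) on $\Omega_k$ with boundary values $H_*$. Use the Iwasawa gauge $g=e^{u/2}n$. Then
$$\Phi\in\sum p_if_i+\mathfrak b,\qquad p_i=P_ie^{-\alpha_i(u)/2}.$$
Constants below are independent of $k$.

*Step 1: domination.* Write $u=\sum u^ih_i$ and $c_i=\omega_i(h_i)>0$. We have $\log|v_i|_{H_k}^2=c_iu^i$. In the Iwasawa gauge, $(\Phi v_i)^\perp=p_if_iv_i$ and $|f_iv_i|^2=c_i$. So (3) gives
$$\Delta u^i\ge-|P_i|^2e^{-\alpha_i(u)},$$
with equality for $u_*$.

We claim that $u^i\le u_*^i$ for all $i$. Otherwise the maximum $m$ of $(u-u_*)^i$ over all indices and points is positive. It is attained for some $i$ at an interior point $x$. Since $\alpha_i(h_l)\le0$ for $l\ne i$ and $\sum_l\alpha_i(h_l)=2$, we get $\alpha_i(u-u_*)(x)\ge2m$. Hence $\Delta(u-u_*)^i>0$ almost everywhere near $x$. This contradicts the strong maximum principle.

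*Step 2: a logarithmic bound.* Let $\delta=\operatorname{dist}(x,\partial\Omega_k)\le t$, and put
$$L=\log(2+r)+\log^+\frac1\delta+\sum_j\log^+\frac1{|z-z_j|}.$$
Lemma 3(b) gives $\log|\Phi|\le CL$. Hence $\alpha_i(u)=2\log|P_i/p_i|\ge-CL$. Step 1 gives $\sum_i\omega_i(u)\le CL$. Since $\sum\omega_i$ is a positive combination of all the simple roots, $|u|\le CL$. Therefore $\big|\log|p_i|\big|\le CL$.

By (4), $g=\gamma(\Phi)\gamma(\varphi)^{-1}$. The entries of $\gamma^{\pm1}$ are polynomials in the linear coordinates on $Z$ and the $1/p_i$. It follows that
$$d_k:=d(H_k,H_*)\le CL .$$

*Step 3: removing the singularities of $L$.* Fix $x_0\in\Omega_k$ and put $a=4(3+|x_0|)^{q+1}$. Let $U\subset\mathbb R^3$ be the ball of radius $a^{-2}$ about $x_0$. By (7) and Lemma 2(a),
$$w=\Big(d_k-a\big(\sqrt t-\inf_{U\cap X}\sqrt t\big)\Big)^+$$
is subharmonic on $U\cap\Omega_k$. It vanishes on $\partial\Omega_k$, so its extension by zero is subharmonic on $U$. Also $d_k-2\le w\le d_k$.

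The mean of $L\,1_{\Omega_k}$ over $U$ is at most $C\log a$. This holds because the singularities of $L$ are logarithmic, along lines and along a sphere of radius at least $1$. The mean value inequality now gives $d_k(x_0)\le C\log(2+|x_0|)$.

*Step 4: the limit.* On a fixed half-ball and for $a$ large, extend $(d_k-a\sqrt t)^+$ by zero outside $\Omega_k$. This function is subharmonic, uniformly bounded, and zero near $t=0$. Lemma 1(a) gives $d_k\le C\sqrt t$ on bounded sets.

By Lemma 3(c), a subsequence of the $H_k$ converges to an adapted solution with the stated distance bound. Lemma 3(a) with $\rho=t_0/2$, together with (5), gives the bound on $\mathfrak a_3$. ∎

## 5. From the boundary condition to holomorphic data

The flag constructed below is the one used in [GW, HM2]. Here it has to be obtained without a rate of convergence in (B).

**Proposition 6.** *Gauge classes of solutions satisfying (B) and (P) correspond bijectively to $N[z]$-classes of pairs $(H,\varphi)$ with $\varphi\in\varphi_*+\mathfrak b[z]$ and $H$ adapted.*

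*Proof.* Such pairs satisfy (B) by §3, and clearly satisfy (P). A frame change $\psi\in N[z]$ preserves adaptedness, since $e^{u_*/2}\psi e^{-u_*/2}=1+O(t)$ on bounded sets.

Conversely, let $\Psi$ satisfy (B) and (P). When working near a boundary point of weight $\lambda$, we translate it to $0$, and $o(1)$ refers to $x\to0$.

*Step 1: a parallel Borel subalgebra.* Use the gauge in (B). For fixed $\Lambda>1$ and $t'\in[t,\Lambda t]$, the $D_3$-transport from $(t,z)$ to $(t',z)$ is
$$\exp\tfrac12\big(u_\lambda(t',z)-u_\lambda(t,z)\big)+o(1). \tag{9}$$
By (5) the exponent is bounded. For $t'=\Lambda t$, every simple root is at least $\log\Lambda-C$ on it.

Use $\mathfrak n_-$ as a chart of $G/B$ centred at $\mathfrak b$. Fix $\Lambda$ so that the model transport from $t$ to $\Lambda t$ contracts $\mathfrak n_-$ by a factor at most $1/4$. For small $x$, the true transport is then a $\frac12$-contraction of the unit ball into itself, and it moves the centre by $o(1)$.

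Fix a small $t_1$. Let $\mathfrak b_t(z)$ be the transport of $\mathfrak b$ from $(t,z)$ to $(t_1,z)$. It converges along $t=\Lambda^{-k}t_1$, uniformly for small $z$. Extend the limit by parallel transport. This gives a continuous parallel field of Borel subalgebras $\mathfrak b'=\mathfrak b+o(1)$.

After a continuous unitary change of frame $1+o(1)$, we have $\mathfrak b'=\mathfrak b$. The transports then lie in $B$, and (9) still holds. Transport from $\Lambda t$ down to $t$ contracts $\mathfrak n$, expands $\mathfrak g/\mathfrak b$, and is the identity on $\mathfrak b/\mathfrak n$. So the nilradical of $\mathfrak b'$ consists exactly of the parallel sections that tend to $0$ as $t\to0$. In particular $\mathfrak b'$ is intrinsic and globally defined.

*Step 2: $\mathfrak b'$ is holomorphic.* Suppose $0$ is not a knot, so that $t\Phi=f+o(1)$. Let $\Pi\in B$ be the transport from $(t,z)$ to $(t_1,z)$. It carries $\Phi(t,z)$ to $\Phi(t_1,z)$.

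At $z=0$, by (9), the torus part of $\Pi$ acts on root spaces of height $-k$ with modulus $t^{k+o(1)}$. Consider the components of $\Phi$ of lowest height, on which $\Pi$ acts through its torus part. Since $|\Phi|\le C/t$, this height is at least $-1$. Thus $\Phi\in Z$ away from the knots. By continuity, $\Phi\in\bigoplus\mathbb Cf_i+\mathfrak b$ everywhere.

Now (4) gives, for small $z$,
$$\Pi=\gamma\big(\Phi(t_1,z)\big)\;t^{-h/2}\;\gamma\big(t\Phi(t,z)\big)^{-1}.$$
The first factor is bounded and the last is close to $1$. So the derivative of $\Pi$ on $G/B$ near $\mathfrak b$ is $O(t)$.

In the gauge (B), the constant section $\mathfrak b$ has $D_1$-derivative $o(1)/t$. Transport commutes with $D_1$, so $\bar\partial\mathfrak b_t=o(1)$. Therefore the distribution $\bar\partial\mathfrak b'$ is a bounded function near $0$, and its essential supremum on $|z|<\varepsilon$ tends to $0$ with $\varepsilon$.

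This holds about every point other than a knot, so $\bar\partial\mathfrak b'=0$ away from the knots. Being continuous, $\mathfrak b'$ is holomorphic at the knots too.

*Step 3: the vanishing orders.* Holomorphic $B$-bundles on $\mathbb C$ are trivial, so we can choose a holomorphic frame with $\mathfrak b'=\mathfrak b$. Then $\varphi\in\sum Q_if_i+\mathfrak b$, where the $Q_i$ are entire and nonzero away from the knots. The Iwasawa gauge differs from the frame of Step 1 by a $T\cap K$-valued function.

Near a knot of weight $\lambda$, (B) and (5) show that $t\Phi$ stays in a compact subset of $Z$ on the cone $t\le|z|$. So at $t=|z|$,
$$2\log|Q_i/z^{\alpha_i(\lambda)}|=\alpha_i(u-u_\lambda)+O(1).$$
By (9), $u-u_\lambda$ changes by $o(1)$ between $t$ and $\Lambda t$. Summing from $t=|z|$ to $t_1$ shows that the right side is $o(|\log|z||)$. Hence $Q_i$ vanishes to order exactly $\alpha_i(\lambda)$. A holomorphic $T$-valued frame change now makes $Q_i=P_i$.

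*Step 4: making $\varphi$ polynomial.* Put $\tau=\prod_j(z-z_j)^{\lambda_j}$. By Kostant's theorem and (P), $\varphi=\operatorname{Ad}_{n\tau^{-1}}s$. Here $s:\mathbb C\to S$ is polynomial, and $n$ is a meromorphic $N$-valued function with poles only at the knots.

Split off principal parts successively along the lower central series of $N$. This gives $n=n_1n_2$ with $n_1$ entire and $n_2$ rational. Then $\operatorname{Ad}_{n_1}^{-1}\varphi$ is entire and rational, hence polynomial. We use this frame.

*Step 5: $H$ is adapted.* Put $g_*=e^{u_*/2}$. By (4),
$$gg_*^{-1}=\gamma(t\Phi)\,\gamma(t\operatorname{Ad}_{g_*}\varphi)^{-1}.$$
At a boundary point other than a knot, both arguments of $\gamma$ approach $\operatorname{Ad}_{T\cap K}f$. So $d(H,H_*)\to0$ there.

Near a knot, both arguments stay in a compact subset of $Z$ on the cone $t\le|z|$. Since $t|\mathfrak a_3|$ and $t|\partial_tu_*|$ are bounded, integrating in $t$ gives
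$$d(H,H_*)\le C+C\log^+(t/|z|).$$
By (7), $\Delta d(H,H_*)\ge-C/t$. The mean value inequality on $B_{t/2}(x)$ shows that $d(H,H_*)$ is bounded. Lemma 1(a) then gives $d(H,H_*)=O(\sqrt t)$.

*Step 6: uniqueness of the pair.* For an adapted pair, (5) and the description in Step 1 give $\mathfrak b'=\mathfrak b$. So two adapted pairs for the same solution differ by an entire $B$-valued frame change $\psi$. It is $N$-valued because the $f_i$-components of $\varphi$ and $\varphi'$ agree. It equals $\gamma(\varphi)\gamma(\varphi')^{-1}$, so it is rational, hence polynomial. ∎

## 6. Proof of Theorem A

Fix $\varphi$. By Proposition 6, it suffices to construct a natural bijection between adapted solutions satisfying (S$_\xi$) and invariant flags of type $\xi$.

### The flag of a solution

Let $H$ be adapted and satisfy (S$_\xi$). Lemma 1(b) gives
$$d(H,H_\varphi)\le Ct. \tag{10}$$
By Lemma 3(a), $\mathfrak a_3$ is bounded on each half-line $[1,\infty)\times\{z\}$.

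We use Kaimanovich's form of the Oseledets theorem [Ka, Theorem 2.1]. It concerns a sequence $y_k$ in $G/K$ whose steps have length $o(k)$ and whose Cartan projections, divided by $k$, converge. Such a sequence lies within $o(k)$ of a geodesic ray with the limiting Cartan velocity.

So for each $z$ there is $g_z\in G$ with
$$d\big(H(t,z),\,g_z^\dagger e^{2t\xi}g_z\big)=o(t). \tag{11}$$
Put $\mathfrak p(z)=\operatorname{Ad}_{g_z}^{-1}\mathfrak p_\xi$. This is the set of vectors in $\mathfrak g$ whose $H$-norm grows at most subexponentially. It contains $\varphi(z)$, by Lemma 3(b).

We show that $\mathfrak p$ is algebraic. Embed $G/P_\xi$ in $\mathbb P(V)$, where $V=\Lambda^{\dim\mathfrak n_\xi}\mathfrak g$, using the top exterior power of the nilradical. The lowest eigenvalue $-\kappa$ of $\xi$ on $V$ is simple, with eigenline $\Lambda^{\rm top}\mathfrak n_\xi$. By (11), the limit
$$\theta(z,[v])=\lim_{t\to\infty}t^{-1}\log|v|_{H(t,z)}$$
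exists and is bounded. It is at least $-\kappa$, with equality exactly when $[v]=\mathfrak p(z)$.

Let $\Sigma\subset\mathbb C\times G/P_\xi$ be the algebraic set of pairs $(z,\mathfrak q)$ with $\varphi(z)\in\mathfrak q$. A regular element lies in only finitely many parabolic subalgebras. So $\Sigma$ is a finite covering over the complement of a finite set $F\subset\mathbb C$.

Let $[v(z)]$ be a local holomorphic section of $\Sigma$. Then $(\varphi v)^\perp=0$, so $\log|v|_H$ is subharmonic by (3). Apply the mean value inequality on $B_\varepsilon(t,z)$, divide by $t$, and let $t\to\infty$. Dominated convergence applies by (8) and (10). We find:

> (∗) Along the section, $\theta$ is at most its average over the disc of radius $\varepsilon$ about $z$, with weight $(\varepsilon^2-|z'-z|^2)^{1/2}$.

Thus $\theta$ is subharmonic on the covering, as a distribution. Each component of the covering is a finitely punctured compact Riemann surface. So the bounded function $\theta$ is almost everywhere constant on each component.

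Every fibre contains a point where $\theta=-\kappa$, so on some component the constant is $-\kappa$. By (∗), $\theta=-\kappa$ at every point of that component. The component is therefore the graph of $\mathfrak p$, and $\mathfrak p$ is algebraic off $F$. Applying (∗) to its algebraic extension across $F$ shows that this extension equals $\mathfrak p$ on $F$ too.

### Uniqueness

Suppose $H$ and $H'$ have the same flag, and put $w=d(H,H')$. This function is subharmonic, and $w\le Ct$ by (10). Two rays as in (11) with the same parabolic stay a bounded distance apart. So $w(t,z)=o(t)$ for each $z$.

Fix $\varepsilon>0$. The mean value inequality on unit balls and dominated convergence give $w\le\varepsilon t+C_\varepsilon$ on $|z|\le1$. For $\eta>0$, the function
$$\big(w-\varepsilon t-C_\varepsilon-\eta\,t\log^+|z|\big)^+$$
is subharmonic on $\mathbb R^3$ after extension by zero. It is $O(t)$ and is supported in a cylinder $|z|\le C_\eta$. Its mean over a ball of radius $R$ with fixed centre is therefore $O(1/R)$, so it vanishes.

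Letting $\eta\to0$ gives $w\le\varepsilon t+C_\varepsilon$ on $X$. Lemma 1(a) with $\rho\to\infty$ gives $w\le C\varepsilon t$. Hence $w=0$.

### Existence

For $\xi=0$ take $H_\varphi$. Now let $\xi\ne0$, and let $\mathfrak p$ be an invariant flag.

Since $K$ acts transitively on $G/P_\xi$ and $X$ is contractible, we can write $H_\varphi=g^\dagger g$ with $\operatorname{Ad}_g\mathfrak p=\mathfrak p_\xi$. In this gauge
$$D_l=D_l^0+\beta_l,$$
where $D_l^0$ commutes with $\xi$ and $\beta_l\in\mathfrak n_\xi$. Put $Y=\sum_l[\beta_l,D_l^{0\dagger}]\in\mathfrak n_\xi$. The last equation of (1) reads
$$\sum_l[D_l^0,D_l^{0\dagger}]+Y+Y^\dagger+\sum_l[\beta_l,\beta_l^\dagger]=0.$$
Projecting to $\mathfrak n_\xi$ gives $|Y|\le C|\beta|^2$.

Let $H'$ be the metric of $g'=e^{t\xi}g$. This change replaces $D_3^0$ by $D_3^0-\xi$, and $\beta_l$ by $\beta_l'=\operatorname{Ad}_{e^{t\xi}}\beta_l$. The first sum above is unchanged, and $Y$ becomes $\operatorname{Ad}_{e^{t\xi}}Y+2[\xi,\beta_3']$. The eigenvalues of $\operatorname{ad}\xi$ on $\mathfrak n_\xi$ are negative. With $\chi=t/(1+t)$, we get
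$$\|M(H')\|\le C\chi|\beta|^2+Ce^{-ct}|\beta|\le C'\big(\chi|\beta|^2+t^{-3/2}\big). \tag{12}$$

To build a barrier, represent $\mathfrak p$ by a nowhere zero polynomial $v:\mathbb C\to V$, and put $\sigma=\log|v|^2_{H_\varphi}$. Let $v_\xi$ be a unit vector in $\Lambda^{\rm top}\mathfrak n_\xi$. By (3),
$$\Delta\sigma=\sum_l|\beta_l^\dagger v_\xi|^2\ge c|\beta|^2 .$$
By (5) and (8), $|\sigma|\le C(|\log t|+\log(2+r))$ and $t|\partial_t\sigma|\le C\log(2+r)$. Hence
$$\Delta(\chi\sigma)\ge c\chi|\beta|^2-Ct^{-3/2}\log(2+r),\qquad|\chi\sigma|\le C\sqrt t\,\log(2+r).$$
Put $\rho=|x+(1,0)|$ and $b_0=\sqrt t\,\rho^{1/10}$. Since $t\le\rho$,
$$-\Delta b_0\ge\Big(\frac14-\frac1{10}-\frac{11}{100}\Big)t^{-3/2}\rho^{1/10}=\frac1{25}\,t^{-3/2}\rho^{1/10}.$$
By (12), Lemma 4 applies with $b=C_1(C_2b_0-\chi\sigma)$ for large constants $C_1,C_2$. It gives a solution $H$ with $d(H,H')\le Cb_0$.

Since $d(H',H_\varphi)\le Ct$, this solution is adapted. Lemma 3(a) gives $t|\mathfrak a_3|\le C(1+r)$.

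Finally fix $z$. We have $g(t,z)=p_t\,g(1,z)$ with $p_t\in P_\xi$, and $p_t^{\pm1}$ grows polynomially by (5) and (8). So does $e^{t\xi}p_t^{\pm1}e^{-t\xi}$. Hence (11) holds with $g_z=g(1,z)$. Thus $H$ satisfies (S$_\xi$) and has flag $\mathfrak p$. This proves Theorem A. ∎

## 7. Instantons

### The parameter space

Take a single knot of weight $\lambda$ at $0$, and put $\mathcal R=\mathbb C[z,z^{-1}]$. A nilpotent $\varphi\in\varphi_\lambda+\mathfrak b[z]$ equals $\operatorname{Ad}_\gamma f$ for a unique $\gamma=\gamma(\varphi)\in N(\mathcal R)z^{-\lambda}$. So the $N[z]$-classes of such $\varphi$ correspond to the cosets
$$G[z]\gamma\subset G[z]N(\mathcal R)z^{-\lambda}\quad\text{with }\operatorname{Ad}_\gamma f\text{ polynomial}.$$

We use the standard Iwasawa decompositions, indexed by all coweights:
$$G(\mathcal R)=\bigsqcup_\nu G[z]N(\mathcal R)z^{-\nu}=\bigsqcup_\mu G[z]N_-(\mathcal R)z^{-\mu}.$$
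In the first, the piece containing $\gamma$ is determined by the following rule:
$$\gamma v_i\text{ has a pole of order }\omega_i(\nu)\text{ at }0,\text{ for each }i. \tag{13}$$
(Use a tensor power of $v_i$ if $\omega_i$ is not a weight of $G$.)

By the second decomposition, after splitting off polynomial parts, each coset has a unique representative $nz^{-\mu}$ with $n\in N_-(\mathbb C[z^{-1}])$ and $n(\infty)=1$. Then $\operatorname{Ad}_{nz^{-\mu}}f=\operatorname{Ad}_n\varphi_\mu$. Its $f_i$-component is $z^{\alpha_i(\mu)}$, so if it is polynomial then $\mu$ is dominant.

Together with (13), this identifies the nilpotent classes with $\bigsqcup_\mu\mathcal I(\lambda,\mu)$.

### Proof of Theorem C

By Theorem A, a solution satisfying (B) with $t|\mathfrak a|$ bounded is $H=H_\varphi$ for a nilpotent $\varphi$. It remains to prove the estimates, including the bound on $t|\mathfrak a|$, for every such $H$. Lemma 3(b) already bounds $t|\Phi|$.

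Write $\gamma(\varphi)=\psi nz^{-\mu}$ with $\psi\in G[z]$. We use two other frames:

* $\tilde H=\psi^\dagger H\psi$, with Higgs field $\tilde\varphi=\operatorname{Ad}_n\varphi_\mu$;
* $\hat H=\gamma(\varphi)^\dagger H\gamma(\varphi)$ on $z\ne0$, with Higgs field $f$.

The Nahm pole metric $t^h$ is also a solution with Higgs field $f$. By (4), (5) and adaptedness, $d(\hat H,t^h)$ is bounded on bounded parts of the cone $t\le|z|$. It tends to $0$ at boundary points $z\neq0$.

*Behaviour at infinity.* We cut off $n$ in a cone, as Dimakis does for $SU(2)$. Let $\zeta$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On $r\ge1$ put
$$m=\exp\big(\zeta(t/|z|)\log n\big),\qquad g'=e^{u_\mu/2}m^{-1},\qquad H'=g'^\dagger g'.$$
Where $t\le|z|$, we have $\Psi(g',\tilde\varphi)=\Psi_\mu$ exactly.

A root vector $f_\alpha\in\mathfrak g_{-\alpha}$ has $H_\mu$-norm comparable to $t^{-\operatorname{ht}\alpha}r^{-\alpha(\mu)}$. Its coefficient in $\tilde\varphi-\varphi_\mu$ is a polynomial of degree less than $\alpha(\mu)$, and is zero for simple $\alpha$. Also $\log n=O(1/|z|)$ at infinity.

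So where $t\ge|z|$, both $t|\tilde\varphi-\varphi_\mu|_{H_\mu}$ and $e^{u_\mu/2}me^{-u_\mu/2}-1$ are $O(r^{-2})$. Each derivative of the latter gains a factor $r^{-1}$. Hence on all of $r\ge1$,
$$t|\Psi(g',\tilde\varphi)-\Psi_\mu|=O(r^{-2}),\qquad\|M(H')\|=O(r^{-4}).$$

On the cone $t\le|z|$, the frame change $nz^{-\mu}$ takes $\tilde H$ to $\hat H$. By (5), it takes $H'$ to a metric within $Ct/|z|$ of $t^h$. By Lemma 1(a), $d(\tilde H,H')$ is locally $O(t)$ at the boundary.

The function $y=(t/r^3)^{1/2}$ is the square root of a harmonic function, and satisfies $-\Delta y\ge\frac14r^{-3}$. For large $a$, the function $(d(\tilde H,H')-ay)^+$ is therefore subharmonic on $r>1$ and zero on $r=1$. Extend it by zero to $X$. By (8) and Lemma 1(b), it vanishes. Thus
$$d(\tilde H,H')\le a/r\qquad(r\ge1). \tag{14}$$

By (14), adaptedness and Lemma 3, both $t|\mathfrak a_3|$ and $t^2|F_A|$ are bounded on $X$. After rescaling $B_{t/2}(x)$ to unit size, $\tilde H$ and $H'$ are bounded in $C^2$ in a suitable frame. Interpolating with (14) shows that they become $C^1$-close as $r\to\infty$. So $t|\Psi-\Psi_\mu|\to0$ in the gauge $(g'^{-\dagger}\tilde Hg'^{-1})^{1/2}g'$.

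*The Nahm pole region.* By (14) and the bound on $t|\mathfrak a_3|$, the function $d(\hat H,t^h)$ is bounded on every cone $t\le C|z|$. Write $\hat H=t^{h/2}e^st^{h/2}$ with $s$ Hermitian. Lemmas 1(a) and 3(c) give
$$|s|+t|\nabla s|+t^2|\nabla^2s|\le Ct/|z|.$$

The linearization of (2) at $\Psi_0$ is $\Delta s+\sum_l[\mathfrak a_l,[\mathfrak a_l,s]]$, as in [T2, (4.7)]. On a spin $j$ summand of $\mathfrak g$ under the principal $\mathfrak{sl}_2$, it equals $\Delta-j(j+1)/t^2$. Every such $j$ is at least $1$. The nonlinear terms are $O(|z|^{-2})$ by the last display. So where $s\ne0$,
$$\Delta|s|\ge2t^{-2}|s|-C|z|^{-2}.$$

Fix $z_0\neq0$ and rescale so that $|z_0|=1$. For a small absolute constant $t_1$ and large $a$, the function $a(t^{7/4}+|z-z_0|^2)$ is a supersolution on $\{t<t_1,\ |z-z_0|<1/2\}$, because $\frac74\cdot\frac34<2$. It dominates $|s|$ on the boundary of that region. Hence $|s|\le C(t/|z|)^{7/4}$. By Lemma 3(c), in the Iwasawa gauge of $\hat H$,
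$$t|\Psi-\Psi_0|+t^2|F_A|\le C(t/|z|)^{7/4}\qquad(t\le|z|). \tag{15}$$
Together with $t^2|F_A|\le C$, this gives $\int_0^\infty|F_A|^2dt\le C|z|^{-3}$. The curvature bound follows by integrating over $|z|>R$.

*The limit $t\to0$.* Use the Iwasawa gauge of $H$. For $|z|\le1$ and $t\le1$, (6) gives $t|\Psi-\Psi_\lambda|\le C\sqrt t$. For $|z|\ge1$, apply (15) to both $\Psi$ and $\Psi_\lambda$. In both cases the gauge of (15) differs from the present one by the same transformation $(z/|z|)^\lambda$. So the bound holds there too. ∎

### Proof of Theorem D

(1) Let $c\in z^{-1}\mathbb C[z^{-1}]$ have a pole of order $p$, and put $n=\exp(cf_\beta)$. Then $nv_i$ has a pole of order $p\,\omega_i(\beta^\vee)$, as required.

If $\alpha_i+\beta$ is not a root, then $\operatorname{Ad}_nf_i=f_i$. Suppose it is a root. Then $\alpha_i-\beta$ is not. This is clear if $\alpha_i$ lies outside the support of $\beta$, and otherwise one of $\alpha_i\pm\beta$ would be a root of the subsystem longer than $\beta$.

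So the $\beta$-string starts at $\alpha_i$ and has $-\alpha_i(\beta^\vee)$ further terms. Thus $\operatorname{Ad}_nf_i$ has a pole of order at most
$$-p\,\alpha_i(\beta^\vee)=\alpha_i(\mu-\lambda)\le\alpha_i(\mu).$$
Hence $\operatorname{Ad}_n\varphi_\mu$ is polynomial.

(2) The $v_i$-component of $nv_i$ is $1$. So if $\mathcal I(\lambda,\mu)\neq\emptyset$, each $\omega_i(\lambda-\mu)$ is a nonnegative integer, which means $\mu\le\lambda$. If $\mu=\lambda$, then $nv_i=v_i$ for all $i$, so $n=1$.

Conversely, suppose $\lambda$ covers $\mu$ in the order on dominant coweights. Stembridge [St, Theorem 2.6] proved that $\lambda-\mu$ is then a coroot which is short in the subsystem spanned by its support. So part (1) applies with $p=1$. Every relation $\mu<\lambda$ refines to a finite chain of covers. The minimal dominant coweights are zero and the minuscule ones.

(The minuscule criterion and the use of root subgroups parallel the classification of very stable Higgs bundles by Hausel–Hitchin [HH] and González [Go].)

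(3) Let $n$ have entries $n_{21}=x$, $n_{32}=y$, $n_{31}=w$ in $z^{-1}\mathbb C[z^{-1}]$. Write $o(\cdot)$ for pole order, with $o(0)=0$. The conditions defining $\mathcal I(\lambda,\mu)$ are
$$yz^{m_1}-xz^{m_2}\in\mathbb C[z],\qquad\max\big(o(x),o(w)\big)=k_1,\qquad\max\big(o(y),o(xy-w)\big)=k_2 .$$
If $k_1=k_2$, they can be met with $x=y=0$.

Suppose $k_1>k_2$, and put $j=o(y)\le k_2$. We claim that $o(x)=k_1-j$.

* If $y=0$, then $o(w)=k_2$, so $o(x)=k_1$.
* If $y\ne0$, then $x\ne0$, since otherwise $k_1=o(w)\le k_2$. Now $o(x)<o(xy)\le k_1$. So $o(w)=k_1$, which forces $o(xy)=k_1$.

Conversely, given $x,y$ with these orders, any $w$ with $o(xy-w)=k_2$ satisfies the last two conditions. The first condition can be met exactly when $yz^{m_1}$ and $xz^{m_2}$ have the same pole order. That is the condition $(j-m_1)^+=(k_1-j-m_2)^+$. ∎

## 8. Proof of Corollary B

Let $s:\mathbb C\to S$ be the polynomial with the prescribed invariants. By Theorem A and Kostant's theorem, we must count the cosets $N[z]n$ for which $\operatorname{Ad}_{n\tau^{-1}}s$ is polynomial. Here $n$ is a rational $N$-valued function with finite poles only at the knots.

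By induction along the lower central series, such a coset amounts to an independent choice of polar part at each knot. So the count is a product of local counts.

Put a knot of weight $\lambda$ at $0$, and let $\mathcal O=\mathbb C[[z]]$ and $\mathcal K=\mathbb C((z))$. The local problem is to count the cosets
$$G(\mathcal O)\gamma\subset G(\mathcal O)N(\mathcal K)z^{-\lambda}\quad\text{with }\operatorname{Ad}_\gamma s\in\mathfrak g(\mathcal O).$$

Since $s(0)$ is regular semisimple, Hensel's lemma gives $s=\operatorname{Ad}_\psi y$ with $\psi\in G(\mathcal O)$ and $y\in\mathfrak h(\mathcal O)$. It also shows that every element of $\mathfrak g(\mathcal O)$ with the same invariants is $G(\mathcal O)$-conjugate to $y$. The centralizer of $y$ is $T(\mathcal K)$. So the cosets with $\operatorname{Ad}_\gamma s\in\mathfrak g(\mathcal O)$ are exactly the distinct cosets $G(\mathcal O)z^{-\nu}\psi^{-1}$, one for each coweight $\nu$.

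Every Borel subalgebra containing $s(0)$ is opposite to $\mathfrak b$. To see this, write it as $\operatorname{Ad}_{nw}\mathfrak b$ with $n\in N$ and $w\in W$. Then $\operatorname{Ad}_w\mathfrak b$ contains $\operatorname{Ad}_n^{-1}s(0)\in f+\mathfrak b$. It therefore contains every $f_i$, so $w$ is the longest element.

Thus $\operatorname{Ad}_{\psi(0)}^{-1}\mathfrak b$ is opposite to every Borel subalgebra containing $\mathfrak h$. It follows that $\psi(0)^{-1}v_i$ has a nonzero component in every extremal weight space. The pole order of $z^{-\nu}\psi^{-1}v_i$ is therefore $\max_w\omega_i(w\nu)=\omega_i(\nu_+)$, where $\nu_+$ is the dominant conjugate of $\nu$.

By the local form of (13), the coset lies in $G(\mathcal O)N(\mathcal K)z^{-\lambda}$ exactly when $\nu\in W\lambda$. The local count is $|W\lambda|$. ∎
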